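\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bw}{{\bf w}}
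\newcommand{\te}{\otimes}
\newcommand{\ad}{\mathcal{E}\mathit{nd}_0\,}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Brill-Noether theorems on arbitrary surfaces]{Brill-Noether theorems and globally generated vector bundles on arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Betti numbers of a general stable bundle of rank at least two on an arbitrary smooth complex projective surface, for every first Chern class, once the discriminant exceeds a linear function of the slope. The answer is numerical, and all unexpected cohomology is caused by fixed curves. In the same range we give a necessary and sufficient condition for the general stable bundle to be globally generated. On Mori dream surfaces, which include all toric and del Pezzo surfaces, the formula for the Betti numbers holds above a bound on the discriminant that is independent of the first Chern class.
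\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

G\"ottsche and Hirschowitz \cite{GH} proved that the cohomology of a general stable bundle on $\PP^2$ is concentrated in one degree. Coskun and Huizenga \cite{CHHirzebruch} showed that this fails on Hirzebruch surfaces, and that the negative section accounts for the whole failure: once it has been removed from the base locus often enough, the number of sections is zero or an Euler characteristic. They went on to decide when the general stable bundle is globally generated. In this paper, we extend both results to every smooth projective surface, for bundles of large discriminant. The surface may have any Kodaira dimension, and it may contain infinitely many negative curves of arbitrary genus.

Let $X$ be a smooth complex projective surface with canonical divisor $K$. Fix an ample divisor $H$ and a rank $r\geq 2$. By a \emph{character} $\bv$ we mean the data of the rank $r$, a determinant and a second Chern class. Its total slope, slope and discriminant are
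$$\nu(\bv)=\frac{c_1(\bv)}{r},\qquad \mu(\bv)=\nu(\bv)\cdot H,\qquad \Delta(\bv)=\frac12\nu(\bv)^2-\frac{\ch_2(\bv)}{r}.$$
Let $M(\bv)$ be the moduli space of $H$-semistable sheaves of character $\bv$. When $\Delta(\bv)$ is large, $M(\bv)$ is irreducible and its general member is a slope stable vector bundle \cite{GL,OGrady}.

Every section of $\cV(-D)$ gives a section of $\cV$ when $D$ is effective. Together with stability, this shows that each $\cV\in M(\bv)$ has at least
$$\beta(\bv):=\max\Big(\{0\}\cup\big\{\chi(\bv(-D)) : D\geq 0,\ \mu(\bv(-D))>K\cdot H\big\}\Big)$$
independent sections. Only finitely many numerical classes $D$ occur here. Our first theorem says that a general bundle has no further sections. We write $\bv^D$ for the Serre dual character, and we put
$$\chi(\bv|_D):=\chi(\bv)-\chi(\bv(-D))=r\big(\nu(\bv)\cdot D+\chi(\OO_D)\big).$$
A \emph{negative cycle} is a nonzero effective divisor whose components have a negative definite intersection matrix.

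\begin{theorem}\label{thm-BN}
There is a constant $C=C(X,H,r)$ with the following property. If
\begin{equation}\label{eq-range}\tag{$\dagger$}
\Delta(\bv)\geq C\,(1+|\mu(\bv)|),
\end{equation}
then the general bundle $\cV\in M(\bv)$ satisfies
$$h^0(X,\cV)=\beta(\bv),\qquad h^2(X,\cV)=\beta(\bv^D).$$
If moreover $\mu(\bv)>0$ and $\chi(\bv)\geq 0$, then $\cV$ has no higher cohomology if and only if $\chi(\bv|_D)\geq 0$ for every negative cycle $D$.
\end{theorem}

No positivity is required of $c_1(\bv)$. The content of the theorem lies in the fact that the bound (\ref{eq-range}) is linear. As $\nu(\bv)$ moves out along a ray in the big cone, the general bundle keeps its sections until the discriminant has order $\mu(\bv)^2$. For example, (\ref{eq-range}) holds for all characters with $\chi(\bv)=0$, $\mu(\bv)>0$ and $\nu(\bv)^2/\mu(\bv)$ sufficiently large. For these characters, Theorem \ref{thm-BN} tells exactly when the theta locus $\{h^0\neq 0\}$ is a proper subset of $M(\bv)$.

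In two situations we can remove the dependence on the slope.

\begin{theorem}\label{thm-constant}
The general bundle $\cV\in M(\bv)$ satisfies $h^0(X,\cV)=\beta(\bv)$ in each of the following cases.
\begin{enumerate}
\item The total slope $\nu(\bv)$ lies in a closed cone $\Sigma\subset N^1(X)_\RR$ whose nonzero classes are big, and $\Delta(\bv)$ exceeds a constant depending only on $X,H,r,\Sigma$.
\item The surface $X$ is a Mori dream surface, and $\Delta(\bv)$ exceeds a constant depending only on $X,H,r$.
\end{enumerate}
\end{theorem}

Thus on a Mori dream surface we know the Betti numbers of every line bundle twist of a very general stable bundle of large discriminant. Our last theorem classifies the characters in the range (\ref{eq-range}) whose general bundle is globally generated.

\begin{theorem}\label{thm-GG}
The constant $C$ can be chosen so that, for every character satisfying (\ref{eq-range}), the general bundle in $M(\bv)$ is globally generated if and only if the following two conditions hold.
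\begin{enumerate}
\item We have $\mu(\bv)>0$ and $\chi(\bv)\geq r+2$.
\item Every negative cycle $D$ satisfies
\begin{equation}\label{eq-star}\tag{$\ast$}
\chi(\bv|_D)\geq r,\quad\text{with equality only if }\nu(\bv)\cdot D=0.
\end{equation}
\end{enumerate}
\end{theorem}

We refer to \cite{CHN} for a survey of the problem of computing the cohomology of a general stable sheaf. Most known results concern special surfaces. Besides $\PP^2$ and $\FF_e$, there are theorems for del Pezzo and other rational surfaces \cite{CHRational,LZ,Zhao,GoLin}, proved with prioritary sheaves, and for K3 and abelian surfaces \cite{CNYK3,CNYAb}, proved with Bridgeland stability. The threshold $\chi\geq r+2$ for global generation appears for $\PP^2$ in \cite{BGJ} and for $\FF_e$ in \cite{CHHirzebruch}. On an arbitrary surface, Coskun and Huizenga \cite{CHPathologies} combined Serre vanishing, elementary modifications and O'Grady's irreducibility theorem to treat a fixed first Chern class and its twists by the polarization. Fixed curves play no role for those classes. We borrow their use of elementary modifications.

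The proofs have two further ingredients. The first is infinitesimal. If a section of a bundle of rank at least two vanishes on no component of a divisor $D$, then cup product with this section maps the deformations of $\cV|_D$ with fixed determinant onto $H^1(D,\cV|_D)$. Since the sections of a general bundle are unobstructed, such a bundle cannot have higher cohomology on $D$ unless it has a fixed curve there. This is in the spirit of the work of Nagy and N\'emethi \cite{NN}, who computed the cohomology of a generic line bundle on the resolution of a surface singularity by optimizing Euler characteristics over cycles.

The second ingredient makes the argument uniform in $c_1$. Zariski decomposition and Nadel vanishing confine the higher cohomology to a negative cycle whose degree is at most linear in the slope. We show that a linear number of elementary modifications makes the deformations of the bundle surject onto those of its restriction to this cycle.

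\begin{remark}
Our results are asymptotic. We do not compute the constants, which involve O'Grady's bound, and for small discriminant the theorems do not recover those of \cite{CHHirzebruch}. We also do not know whether the term $|\mu(\bv)|$ in Theorem \ref{thm-BN} is ever needed; see \S\ref{ssec-notes}.
\end{remark}

\subsection*{Organization of the paper} In \S\ref{sec-prelim}, we recall what we need about moduli spaces, elementary modifications and Zariski decompositions. In \S\ref{sec-curves}, we study the restriction of a general bundle to a possibly reducible and nonreduced curve. Theorems \ref{thm-BN} and \ref{thm-constant} are proved in \S\ref{sec-BN}. In \S\ref{sec-gg}, we prove Theorem \ref{thm-GG} and end with an open problem.

\section{Preliminaries}\label{sec-prelim}

In this section, we fix notation and record the standard results used later. Replacing $H$ by a multiple changes neither stability nor $\beta$, so we assume that $H$ is very ample. We write $\ad\cV$ for the traceless endomorphisms of a bundle $\cV$, and $\PP\cV$ for its bundle of one-dimensional quotients. An irreducible curve is a \emph{fixed curve} of $\cV$ if every global section of $\cV$ vanishes on it.

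\subsection{Numerical invariants} The Riemann-Roch formula reads
$$\chi(\bv)=r\Big(\chi(\OO_X)+\frac12\nu(\bv)\cdot(\nu(\bv)-K)-\Delta(\bv)\Big).$$
Call a divisor $D\geq 0$ \emph{admissible} for $\bv$ if $\mu(\bv(-D))>K\cdot H$. If $\cV$ is slope semistable and $D$ is admissible, then $H^2(X,\cV(-D))=0$ by Serre duality. Hence
\begin{equation}\label{eq-lower}
h^0(X,\cV)\geq h^0(X,\cV(-D))\geq\chi(\bv(-D)),
\end{equation}
and $h^0(X,\cV)\geq\beta(\bv)$.

\begin{lemma}\label{lem-admissible}
Suppose $\mu(\bv)>0$, $\chi(\bv)\geq 0$, and $\Delta(\bv)$ exceeds a suitable constant depending on $X$ and $H$. Let $D$ be zero or a negative cycle. If $\chi(\bv|_D)\leq r$, then $D$ is admissible.
\end{lemma}
\begin{proof}
Put $\theta=\nu(\bv)-\frac12K$. By Riemann-Roch,
$$\theta^2\geq 2\Delta(\bv)-2\chi(\OO_X)+\tfrac14K^2,\qquad (\theta-D)^2=\theta^2-\tfrac2r\chi(\bv|_D)\geq\theta^2-2.$$
The function $(\theta-tD)^2$ is concave in $t$, so it is at least $\theta^2-2$ on $[0,1]$. If $\Delta(\bv)$ is large, the Hodge index theorem gives $|(\theta-tD)\cdot H|>|K\cdot H|$ on this interval. The sign is positive at $t=0$ because $\mu(\bv)>0$, so it is positive at $t=1$. Therefore $(\theta-D-\frac12K)\cdot H>0$.
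\end{proof}

\subsection{Moduli spaces} We use the following theorem of Gieseker-Li \cite{GL} and O'Grady \cite{OGrady}; see also \cite[Chapters 5 and 9]{HL}.

\begin{theorem}\label{thm-OGrady}
There is a constant $\Delta_0=\Delta_0(X,H,r)$ such that $M(\bv)$ is nonempty and irreducible whenever $\Delta(\bv)\geq\Delta_0$. Its general member $\cV$ is then a slope stable vector bundle with $H^2(X,\ad\cV)=0$.
\end{theorem}

The theorem is usually stated for one determinant at a time. The constant is uniform because twisting by a line bundle preserves $\Delta$ and slope stability, and $\Pic(X)/r\Pic(X)$ is finite. All moduli spaces below satisfy $\Delta(\bv)\geq\Delta_0$. An open property therefore holds for the general member of $M(\bv)$ as soon as it holds for one slope stable sheaf of character $\bv$.

There is a smooth irreducible variety $S$, \'etale over $M(\bv)$, carrying a family of bundles $\cV_t$ whose Kodaira-Spencer maps identify $T_tS$ with $H^1(X,\ad\cV_t)$. We shrink $S$ freely.

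\begin{lemma}\label{lem-cup}
Fix a coherent sheaf $\cF$ on $X$. For general $\cV\in M(\bv)$, the cup product
$$H^1(X,\ad\cV)\te H^0(X,\cV\te\cF)\to H^1(X,\cV\te\cF)$$
vanishes.
\end{lemma}
\begin{proof}
The sheaves $\cV_t\te\cF$ form a flat family. On the open subset of $S$ where $h^0$ is minimal, every section extends to nearby members by Grauert's theorem. The cup product is the first-order obstruction to such an extension.
\end{proof}

The next definition is the traceless version of the prioritary condition used in \cite{Walter,CHHirzebruch}.

\begin{definition}
Let $D\geq 0$. A torsion-free sheaf $\cV$ is \emph{$D$-good} if $\Ext^2(\cV,\cV(-D))_0=0$. Equivalently, every homomorphism $\cV\to\cV(K+D)$ is multiplication by a section of $\OO_X(K+D)$.
\end{definition}

This condition is open, by semicontinuity of $\dim\Hom(\cV,\cV(K+D))$. It depends only on the linear equivalence class of $D$, and it implies the same condition for every $0\leq D'\leq D$. If $\cV$ is a $D$-good vector bundle, then the restriction map
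\begin{equation}\label{eq-restriction}
H^1(X,\ad\cV)\to H^1(D,\ad\cV|_D)
\end{equation}
is surjective.

\subsection{Elementary modifications} Let $\cV$ be a vector bundle of character $\bv$. Choose $k$ general points $(p_i,\lambda_i)\in\PP\cV$, where $\lambda_i$ is a linear form on the fiber of $\cV$ at $p_i$, and put
$$\cV^{(k)}=\ker\Big(\cV\xrightarrow{(\lambda_i)}\bigoplus_{i=1}^k\OO_{p_i}\Big).$$
Its character $\bv^{(k)}$ has the same determinant as $\bv$, and
$$\chi(\bv^{(k)})=\chi(\bv)-k,\quad \Delta(\bv^{(k)})=\Delta(\bv)+\frac kr,\quad \beta(\bv^{(k)})=\max\{0,\beta(\bv)-k\}.$$
If $\cV$ is slope stable, then so is $\cV^{(k)}$.

\begin{lemma}\label{lem-modification}
Let $\cF$ be a torsion-free sheaf of rank one and let $D\geq0$.
\begin{enumerate}
\item We have $h^0(X,\cV^{(k)}\te\cF)=\max\{0,h^0(X,\cV\te\cF)-k\}$.
\item The sheaves $\cV^{(k)}\te\cF$ and $\cV\te\cF$ have the same $H^2$. If $k\leq h^0(X,\cV\te\cF)$, they also have the same $H^1$.
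\item If $k\geq h^0(X,\ad\cV(K+D))$, then $\cV^{(k)}$ is $D$-good.
\end{enumerate}
\end{lemma}
\begin{proof}
A nonzero section of $\cV\te\cF$ is not killed by a general linear form at a general point. This gives (1) by induction on $k$, and (2) follows from the long exact sequence.

A homomorphism $\cV^{(k)}\to\cV^{(k)}(K+D)$ extends to the double duals. The extension preserves each hyperplane $\ker\lambda_i$, and so does its traceless part. A nonzero section of $\ad\cV(K+D)$ is not scalar at a general point, so it does not preserve a general hyperplane there. Each new point therefore cuts down the space of possible traceless parts until that space is zero.
\end{proof}

\begin{corollary}\label{cor-propagate}
Let $\cV$ be a slope stable bundle of character $\bv$. If $h^0(X,\cV)=\beta(\bv)$ or $h^0(X,\cV)\leq k$, then the general member of $M(\bv^{(k)})$ has $h^0=\beta(\bv^{(k)})$.
\end{corollary}
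\begin{proof}
The sheaf $\cV^{(k)}$ attains the lower bound $\beta(\bv^{(k)})$. Apply semicontinuity.
\end{proof}

\subsection{Zariski decompositions and multiplier ideals} Our reference is \cite[\S2.3.E and Chapter 9]{Laz}. An effective $\QQ$-divisor $M$ has a Zariski decomposition $M=P+N$. Here $P$ is nef, $N\geq0$ depends only on the numerical class of $M$, and $\lceil N\rceil$ is zero or a negative cycle. Every effective $\QQ$-divisor numerically equivalent to $M$ contains $N$. In particular, if $M$ is integral, then all sections of $\OO_X(M)$ vanish on $\lceil N\rceil$. A negative cycle $D$ is its own negative part, so $h^0(X,\OO_X(D))=1$.

The multiplier ideal of a $\QQ$-divisor $N\geq0$ satisfies
$$\OO_X(-\lceil N\rceil)\subset\cJ(N)\subset\OO_X(-\lfloor N\rfloor),$$
and the second inclusion has finite colength. Nadel's vanishing theorem states that $\OO_X(K+M)\te\cJ(N)$ has no higher cohomology if $M$ is an integral divisor and $M-N$ is nef and big.

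A coherent sheaf $\cF$ is \emph{regular} if $H^1(X,\cF(-H))=H^2(X,\cF(-2H))=0$. By Mumford's theorem, $\cF(jH)$ is then globally generated and has no higher cohomology for all $j\geq0$.

\section{Restrictions to curves}\label{sec-curves}

In this section, we study the restriction of a general bundle to an effective divisor $D$ for which it is $D$-good. The divisor may be singular, reducible and nonreduced.

\subsection{Cup product with a section} The following lemma is the source of the difference between rank one and higher rank.

\begin{lemma}\label{lem-key}
Let $\cU$ be a vector bundle of rank at least $2$ on an effective divisor $D$. Let $\cG$ be either $\cU$ or the subsheaf $\mathfrak m_p\,\cU$ of sections vanishing at a point $p\in D$. Given $s\in H^0(D,\cG)$, let $D_s\leq D$ be the largest divisor on which $s$ vanishes, and let $\cG'$ be the image of $\cG$ in $\cU|_{D_s}$. Then the sequence
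$$H^1(D,\ad\cU)\xrightarrow{\ \cup s\ }H^1(D,\cG)\to H^1(D_s,\cG')\to0$$
is exact.
\end{lemma}
\begin{proof}
Divisors on $X$ have no embedded points, so vanishing on a divisor can be checked at generic points. Thus $D_s$ is well defined, and $D_s=D$ only if $s=0$.

Let $\cK$ be the kernel of $\cG\to\cG'$. Evaluation on $s$ defines a map $e:\ad\cU\to\cK$. We claim that $e$ is surjective at the generic point of every component $\Gamma$ of $D$. Let $z$ be a local equation of $\Gamma$ and let $j$ be its coefficient in $D_s$. At the generic point we have $\cK=z^j\cU$, and $s=z^ju_1$ for some basis $u_1,u_2,\ldots$ of $\cU$. Since the rank is at least $2$, every vector is the first column of a traceless matrix. This proves the claim.

Hence the cokernel of $e$ has finite length. Since $H^1$ is right exact on a curve, $H^1(D,\ad\cU)\to H^1(D,\cK)$ is surjective. The lemma follows from the cohomology sequence of $0\to\cK\to\cG\to\cG'\to0$.
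\end{proof}

\begin{proposition}\label{prop-fixed}
Let $\cV$ be a $D$-good bundle of rank $r$ such that the cup product
$$H^1(X,\ad\cV)\te H^0(X,\cV)\to H^1(X,\cV)$$
vanishes. If no component of $D$ is a fixed curve of $\cV$, then $H^1(D,\cV|_D)=0$.
\end{proposition}
\begin{proof}
A general section $s\in H^0(X,\cV)$ vanishes on no component of $D$. By Lemma \ref{lem-key}, cup product with $s|_D$ maps $H^1(D,\ad\cV|_D)$ onto $H^1(D,\cV|_D)$. By the hypothesis and the surjectivity of (\ref{eq-restriction}), this map is zero.
\end{proof}

\subsection{Global generation along a curve} Next we show that the numerical condition (\ref{eq-star}) rules out base points, including those that move with the bundle.

\begin{proposition}\label{prop-localgg}
Let $Z$ be an effective divisor such that the general bundle in $M(\bv)$ is $Z$-good. Suppose that (\ref{eq-star}) holds for every divisor $0<D\leq Z$. Then for general $\cV\in M(\bv)$, the bundle $\cV|_Z$ is globally generated and $H^1(Z,\cV|_Z)=0$.
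\end{proposition}
\begin{proof}
We prove the conclusion for all $0\leq D\leq Z$ by induction on $D$, the case $D=0$ being empty. After shrinking $S$, we may assume that every $\cV_t$ is $Z$-good and satisfies the conclusion on every proper subdivisor of $D$.

Since $\chi(\bv|_D)>0$, the bundle $\cV_t|_D$ has a nonzero section $s$. The divisor $D_s$ is a proper subdivisor, so $\cup s$ is surjective by Lemma \ref{lem-key}. For general $t$ this map is zero, by Lemma \ref{lem-cup} with $\cF=\OO_D$ and the surjectivity of (\ref{eq-restriction}). We may therefore assume that $H^1(D,\cV_t|_D)=0$ for all $t$. The spaces $H^0(D,\cV_t|_D)$ then form a vector bundle of rank $\chi(\bv|_D)$ on $S$.

Let $B$ be the closed set of triples $(t,p,\lambda)$, with $p\in D$ and $(p,\lambda)\in\PP\cV_t$, such that $\lambda(s(p))=0$ for all $s\in H^0(D,\cV_t|_D)$. Suppose for contradiction that $B$ dominates $S$. We choose an irreducible closed subset $B'\subset B$ dominating $S$ as follows.
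\begin{enumerate}
\item[(a)] If the part of $B$ lying over a single point of $D$ dominates $S$, we take $B'$ inside this part.
\item[(b)] Otherwise, we take any component of $B$ dominating $S$. It also dominates a component $\Gamma$ of $D$.
\end{enumerate}
Let $(t,p,\lambda)$ be a general point of $B'$. By generic smoothness, the tangent space of $B'$ at this point surjects onto $T_tS$. Put $\cU=\cV_t|_D$ and $\cG=\mathfrak m_p\,\cU$. The values at $p$ of the sections of $\cU$ lie in $\ker\lambda$, so
$$h^0(D,\cG)\geq\chi(\bv|_D)-r+1.$$
In case (a), choose any nonzero $s\in H^0(D,\cG)$.

In case (b), $p$ is a smooth point of $\Gamma$, and $\cU$ is generated by global sections at some other point of $\Gamma$. The wedge product of $r$ sections generating there is a nonzero section of $\det\cU|_\Gamma$ which vanishes at $p$. Thus $\nu(\bv)\cdot\Gamma>0$. For every component $\Gamma'$ of $D$, condition (\ref{eq-star}) gives $\nu(\bv)\cdot\Gamma'\geq1-\chi(\OO_{\Gamma'})\geq0$. Hence $\nu(\bv)\cdot D>0$, and (\ref{eq-star}) gives $h^0(D,\cG)\geq2$. We can therefore choose a nonzero $s\in H^0(D,\cG)$ such that $\lambda$ kills the derivative of $s|_\Gamma$ at $p$.

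In either case, extend $s$ to a family $\tilde s$ of sections over a neighborhood of $t$. In a local trivialization, differentiate the identity $\lambda'(\tilde s(t',p'))=0$, which holds for $(t',p',\lambda')\in B'$. The variation of $\lambda'$ contributes nothing because $s(p)=0$. The variation of $p'$ contributes nothing, either because $p'$ is constant or by the choice of $s$. We conclude that
\begin{equation}\label{eq-derivative}
\lambda\big(\partial_\eta\tilde s(p)\big)=0\qquad\text{for all }\eta\in T_tS.
\end{equation}

Since $H^1(D,\cU)=0$, the group $H^1(D,\cG)$ is the cokernel of the evaluation map $H^0(D,\cU)\to\cU|_p$. Thus $\lambda$ induces a nonzero linear form on it. The class of $\partial_\eta\tilde s(p)$ in this cokernel is the obstruction to deforming $s$ in the direction $\eta$ as a section vanishing at $p$. Up to sign, it equals $\eta|_D\cup s$. By (\ref{eq-derivative}) and the surjectivity of (\ref{eq-restriction}), the map $\cup s:H^1(D,\ad\cU)\to H^1(D,\cG)$ is not surjective.

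On the other hand, $\cU|_{D_s}$ is globally generated with vanishing $H^1$ by induction. The sheaf $\cG'$ of Lemma \ref{lem-key} therefore has vanishing $H^1$, and $\cup s$ is surjective. This contradiction completes the proof.
\end{proof}

\section{The Brill-Noether theorem}\label{sec-BN}

In this section, we prove Theorems \ref{thm-BN} and \ref{thm-constant}. Since $\Pic(X)/r\Pic(X)$ is finite, we may treat its classes one at a time. Fix a slope stable bundle $\cW$ of rank $r$ whose determinant lies in the given class and whose character $\bw$ has $\Delta(\bw)\geq\Delta_0$. The characters we need to consider are then
\begin{equation}\label{eq-v}
\bv=\bw(L)^{(m)},\qquad m=r\big(\Delta(\bv)-\Delta(\bw)\big)\geq0,
\end{equation}
where $L$ is a divisor. We abbreviate $h^0(X,\OO_X(M))$ to $h^0(M)$.

\subsection{Confining the cohomology to a negative cycle} We begin by comparing the twists of $\cW$ with line bundles.

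\begin{lemma}\label{lem-A}
There are a positive multiple $A$ of $H$ and an integer $n\geq 1$ with the following properties.
\begin{enumerate}
\item Both $\cW$ and $\ad\cW(K)$ are subbundles of $\OO_X(A)^n$.
\item We have $H^0(X,\cW(A-2H))\neq0$ and $\mu(\bw(A))>K\cdot H$.
\item If $L$ is a divisor, $N\geq0$ is a $\QQ$-divisor and $L-A-N$ is nef, then $\cW(L-jH)\te\cJ(N)$ has no higher cohomology for $j\leq3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (2) hold for all large multiples $A$, by Serre's theorem. For (3), choose exact sequences of vector bundles
$$0\to\cK\to\OO_X(-b_0H)^{n_0}\to\cW\to0,\qquad \OO_X(-b_1H)^{n_1}\to\cK\to0.$$
Take $A$ so that $A-K-(b_i+3)H$ is ample for $i=0,1$, and put $\cF=\OO_X(L-jH)\te\cJ(N)$. By Nadel vanishing, the sheaves $\cF(-b_iH)$ have no higher cohomology. Since $H^2$ is right exact, $\cW\te\cF$ and $\cK\te\cF$ have no $H^2$. Finally, $H^1(X,\cW\te\cF)$ injects into $H^2(X,\cK\te\cF)$.
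\end{proof}

The next proposition is the main step in the proofs of Theorems \ref{thm-BN} and \ref{thm-GG}.

\begin{proposition}\label{prop-main}
Suppose $L-A$ is effective. Let $N$ be the negative part of its Zariski decomposition, and put $Z=\lceil N\rceil$. Let $k$ be an integer with
$$n\,h^0(A+Z)\leq k\leq h^0(L-A).$$
Then $Z$ is admissible for $\bw(L)$, and the general bundle $\cV\in M(\bw(L)^{(k)})$ has the following properties.
\begin{enumerate}
\item It is $Z$-good.
\item The sheaf $\cV(-H)\te\cJ(N)$ is regular.
\item For some $0\leq D\leq Z$ we have $h^0(X,\cV)=\chi(\cV(-D))=\beta(\bw(L)^{(k)})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Every section of $\OO_X(L-A)$ vanishes on $Z$. In particular $L-A-Z$ is effective, so $Z$ is admissible by Lemma \ref{lem-A}(2). This does not use the inequalities on $k$.

The sheaf $\cW(L)^{(k)}$ is slope stable and locally free along $Z$. Properties (1) and (2) are open among such sheaves, so it is enough to check them for this one. By Lemma \ref{lem-A}(1), we have $h^0(X,\ad\cW(K+Z))\leq n\,h^0(A+Z)\leq k$. Thus (1) follows from Lemma \ref{lem-modification}(3).

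Since $\OO_X(-Z)\subset\cJ(N)$, multiplication by a nonzero section of $\cW(A-2H)$ shows that
$$h^0\big(X,\cW(L-2H)\te\cJ(N)\big)\geq h^0(L-A)\geq k.$$
By Lemmas \ref{lem-A}(3) and \ref{lem-modification}(2),
$$H^1\big(X,\cW(L)^{(k)}(-2H)\te\cJ(N)\big)=H^2\big(X,\cW(L)^{(k)}(-3H)\te\cJ(N)\big)=0.$$
This is (2).

Now let $\cV$ be general, and put $Z'=\lfloor N\rfloor$. By (2), we have $H^1(X,\cV\te\cJ(N))=0$. As $\cJ(N)$ has finite colength in $\OO_X(-Z')$, it follows that $H^1(X,\cV(-Z'))=0$. We may assume that $\cV$ satisfies Lemma \ref{lem-cup} for the finitely many line bundles $\OO_X(-D)$ with $0\leq D\leq Z'$. Choose such a $D$ that is maximal with the property $H^0(X,\cV(-D))=H^0(X,\cV)$. No component of $Z'-D$ is a fixed curve of $\cV(-D)$. By Proposition \ref{prop-fixed}, the last term of
$$0\to\cV(-Z')\to\cV(-D)\to\cV(-D)|_{Z'-D}\to0$$
has no $H^1$. Hence $H^1(X,\cV(-D))=0$. Since $D$ is admissible, $H^2(X,\cV(-D))=0$ as well. Therefore $h^0(X,\cV)=\chi(\cV(-D))$, and (3) follows from (\ref{eq-lower}).
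\end{proof}

\subsection{The linear bound}\label{ssec-linear} We now choose $k$. Restriction to a smooth curve in $|bH|$ shows that
\begin{equation}\label{eq-curve}
h^0(M)\leq h^0(M-bH)+b\,|M\cdot H|+1
\end{equation}
for every divisor $M$ and every $b\geq1$. We apply this twice. First, $h^0(X,\cW(L))\leq n\,h^0(L+A)$, and (\ref{eq-curve}) compares $h^0(L+A)$ with $h^0(L-A)$. Second, if $D$ is zero or a negative cycle, then $h^0(D)=1$, and so
$$h^0(A+D)\leq A\cdot(A+D)+2.$$
If $D$ is admissible for $\bw(L)$, then $D\cdot H<\mu(\bw)+L\cdot H-K\cdot H$. Consequently, there is a positive integer $c$, independent of $L$, such that
$$k:=c\,(1+|L\cdot H|)$$
satisfies
\begin{align}
h^0(X,\cW(L))&\leq n\,h^0(L-A)+k,\label{eq-k1}\\
n\,h^0(A+D)&\leq k\label{eq-k2}
\end{align}
for every admissible $D$ that is zero or a negative cycle.

For the character (\ref{eq-v}) we have $\mu(\bv)=\mu(\bw)+L\cdot H$. We may thus choose $C$ so large that (\ref{eq-range}) implies
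\begin{equation}\label{eq-m}
m\geq(n+1)k
\end{equation}
as well as the bound on the discriminant in Lemma \ref{lem-admissible}.

\begin{proof}[Proof of Theorem \ref{thm-BN}]
If $h^0(L-A)<k$, then $h^0(X,\cW(L))<m$ by (\ref{eq-k1}) and (\ref{eq-m}). By Corollary \ref{cor-propagate}, the general member of $M(\bv)$ has $h^0=\beta(\bv)=0$.

If $h^0(L-A)\geq k$, then $L-A$ is effective, and Proposition \ref{prop-main} applies by (\ref{eq-k2}). The general bundle in $M(\bw(L)^{(k)})$ therefore has $h^0=\beta$. Since $m\geq k$, Corollary \ref{cor-propagate} gives $h^0(X,\cV)=\beta(\bv)$ for general $\cV\in M(\bv)$. The argument also shows that if $\beta(\bv)>0$, then $\beta(\bv)=\chi(\bv(-D))$ for a divisor $D$ that is zero or a negative cycle.

The Serre dual of a general bundle in $M(\bv)$ is a general bundle in $M(\bv^D)$. We have $\Delta(\bv^D)=\Delta(\bv)$ and $\mu(\bv^D)=K\cdot H-\mu(\bv)$. The formula for $h^2$ follows after enlarging $C$.

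Finally, suppose $\mu(\bv)>0$ and $\chi(\bv)\geq0$. The zero divisor is admissible by Lemma \ref{lem-admissible}, so $h^2(X,\cV)=0$ and $h^1(X,\cV)=\beta(\bv)-\chi(\bv)$. If this is positive, we have just seen that $\chi(\bv(-D))>\chi(\bv)$ for some negative cycle $D$; that is, $\chi(\bv|_D)<0$. Conversely, a negative cycle with $\chi(\bv|_D)<0$ is admissible by Lemma \ref{lem-admissible}, so $\beta(\bv)>\chi(\bv)$.
\end{proof}

\begin{example}\label{ex-BN}
On $\FF_e$ with $e\geq1$, the negative cycles are the multiples of the negative section $E$, and
$$\chi(\bv|_{jE})=rj\Big(\nu(\bv)\cdot E+1+\frac{e(j-1)}2\Big).$$
The criterion of Theorem \ref{thm-BN} becomes $\nu(\bv)\cdot E\geq-1$, in agreement with \cite{CHHirzebruch}. On a del Pezzo surface of any degree, a negative cycle is supported on disjoint $(-1)$-curves. The criterion is then $\nu(\bv)\cdot E\geq-1$ for all $(-1)$-curves $E$.

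In general, irreducible curves do not suffice. Let $R_1,R_2$ be $(-2)$-curves with $R_1\cdot R_2=1$, and suppose $\nu(\bv)\cdot R_i=-1$. Then $\chi(\bv|_{R_i})=0$, but $\chi(\bv|_{R_1+R_2})=-r$.
\end{example}

\subsection{Bounds independent of the slope} Inside a closed subcone of the big cone, only finitely many negative curves matter, and $k$ can be kept bounded.

\begin{proof}[Proof of Theorem \ref{thm-constant}(1)]
By Theorem \ref{thm-BN}, it suffices to treat large values of $\mu(\bv)$. The slice $\{x\in\Sigma:x\cdot H=1\}$ is a compact subset of the big cone. Hence there are finitely many effective divisors $G_i$ spanning a cone that contains a neighborhood of this slice. For $\mu(\bv)$ large, the class $L-A=\nu(\bv)-\nu(\bw)-A$ lies in this cone. Its negative part $N$ is then supported on $\bigcup G_i$, so there are finitely many possibilities for the support of $Z=\lceil N\rceil$.

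We claim that $h^0(A+Z)$ is bounded. Fix a nonempty negative definite support, and choose a cycle $Z_0$ with this support such that $(A+Z_0)\cdot\Gamma\leq0$ for all its components $\Gamma$. Any nonzero effective cycle $Z_1$ on these curves has a component $\Gamma$ with $Z_1\cdot\Gamma<0$, and $\Gamma$ is a fixed curve of $\OO_X(A+Z_0+Z_1)$. By induction on $Z_1$,
$$h^0(A+Z)\leq h^0(A+Z_0+Z)=h^0(A+Z_0).$$
This proves the claim. Fix $k$ with $n\,h^0(A+Z)\leq k$ in all cases.

If $M$ is a big divisor and $G\geq0$ is $\QQ$-linearly equivalent to $M$, then $\OO_X(K+3H+M)\te\cJ(G)$ is regular by Nadel vanishing. In particular, $K+3H+M$ is effective. Choose $b$ with $h^0(bH)\geq k$. For $\mu(\bv)$ large, $L-A-K-(b+3)H$ is big, so $h^0(L-A)\geq h^0(bH)\geq k$. Proposition \ref{prop-main} and Corollary \ref{cor-propagate} now give the formula whenever $m\geq k$.
\end{proof}

A Mori dream surface has $H^1(X,\OO_X)=0$, and its nef cone is spanned by finitely many nonzero base point free divisors $P_1,\ldots,P_s$ \cite{HK}. These are the only properties we use.

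\begin{proof}[Proof of Theorem \ref{thm-constant}(2)]
For a nonempty subset $I\subset\{1,\ldots,s\}$, let $f_I:X\to Y_I$ be the Stein factorization of the product of the morphisms given by $|P_i|$, $i\in I$. For $i\in I$ we have $P_i=f_I^*Q_i$, where the $Q_i$ are nef and their sum is ample. Either $f_I$ is birational or $Y_I\cong\PP^1$. The divisorial parts of the scheme-theoretic fibers of all the $f_I$ therefore lie in finitely many linear equivalence classes.

By Lemma \ref{lem-modification}(3), after increasing $\Delta(\bw)$ we may assume that the general bundle in $M(\bw)$ is $D$-good for each of these divisors $D$. Since $\Pic(X)$ is countable, we may choose such a bundle $\cW$ which also satisfies Lemma \ref{lem-cup} for every line bundle. Choose $A$ for this $\cW$ as in Lemma \ref{lem-A}. Let $\Lambda\subset\Pic(X)$ be the set of $L$ such that $\cW(L)$ has no fixed curve. We claim that all but finitely many $L\in\Lambda$ satisfy
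\begin{equation}\label{eq-mds}
\mu(\bw(L))>K\cdot H\qquad\text{and}\qquad H^1(X,\cW(L))=0.
\end{equation}

If $L\in\Lambda$, then $\OO_X(L+A)$ has no fixed curve, because $\cW$ is a subbundle of $\OO_X(A)^n$. Thus $L+A$ is nef. There are finitely many nef line bundles of bounded degree, which takes care of the first condition.

Suppose the second condition fails for infinitely many $L_j\in\Lambda$. Each $L_j$ is the sum of a nonnegative integral combination of the $P_i$ and a member of a fixed finite set. After passing to a subsequence, we can write
$$L_j=L'+\sum_{i\in I}a_{ij}P_i,$$
where $L'$ and $I\neq\emptyset$ are fixed and $a_{ij}\to\infty$ for every $i\in I$. Put $f=f_I$. By Proposition \ref{prop-fixed}, $\cW(L_j)$ has no $H^1$ on the divisorial part of any fiber of $f$, and hence none on the fiber itself. The fibers have dimension at most one, so $R^1f_*$ is right exact and commutes with restriction to fibers. Thus $R^1f_*\cW(L_j)=0$, and
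$$H^1(X,\cW(L_j))=H^1\Big(Y_I,f_*\cW(L')\te\OO_{Y_I}\big(\textstyle\sum_{i\in I}a_{ij}Q_i\big)\Big).$$
This vanishes for large $j$ by Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz}, a contradiction. The claim follows.

Let $b$ bound $h^0(X,\cW(L))$ for the finitely many exceptional $L\in\Lambda$. Now let $L$ be any divisor with $h^0(X,\cW(L))>b$, and let $D$ be the largest effective divisor on which all sections of $\cW(L)$ vanish. Then $L-D$ lies in $\Lambda$ and satisfies (\ref{eq-mds}). Hence $D$ is admissible and $h^0(X,\cW(L))=\chi(\bw(L-D))=\beta(\bw(L))$. By Corollary \ref{cor-propagate}, the formula holds for $\bw(L)^{(m)}$ for every $L$ and every $m\geq b$.
\end{proof}

\section{Globally generated bundles}\label{sec-gg}

In this section, we prove Theorem \ref{thm-GG}. We keep the notation of \S\ref{ssec-linear}. Global generation is an open condition among sheaves with no higher cohomology. To prove sufficiency, it is therefore enough to construct one globally generated slope stable sheaf of character $\bv$ with no higher cohomology.

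\subsection{Modifications of globally generated bundles} The threshold $r+2$ comes from the classical general position theorem.

\begin{lemma}\label{lem-trisecant}
Let $\cV$ be a globally generated bundle of rank $r$ such that the morphism $\phi:\PP\cV\to\PP H^0(X,\cV)$ is birational onto its image. If $h^0(X,\cV)-j\geq r+2$, then $\cV^{(j)}$ is globally generated.
\end{lemma}
\begin{proof}
We may assume $j\geq1$. The image $Y$ of $\phi$ is an irreducible nondegenerate variety of dimension $r+1$ and codimension $d=h^0(X,\cV)-r-2\geq j$. Apply the general position theorem \cite[Chapter III, \S1]{ACGH} to a general curve section of $Y$. It shows that a general $d$-plane meets $Y$ transversely in points any $d+1$ of which are linearly independent. The span of $j$ of these points therefore meets $Y$, as a scheme, in exactly those $j$ reduced points.

The variety parameterizing $j$ independent points of $Y$ together with a $d$-plane through them is irreducible, and it dominates both $Y^j$ and the Grassmannian. Hence the same conclusion holds for the span $\Pi$ of $j$ general points of $Y$. As $\phi$ is an isomorphism over a dense open subset of $Y$, the scheme $\phi^{-1}(\Pi)$ consists of the $j$ reduced points $(p_i,\lambda_i)$ defining $\cV^{(j)}$.

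The linear forms vanishing on $\Pi$ are the sections of $\cV^{(j)}$. If $\cQ$ is the cokernel of $H^0(X,\cV^{(j)})\te\OO_X\to\cV$, then $\PP\cQ=\phi^{-1}(\Pi)$. Thus $\cQ$ is supported at the $p_i$ and has one-dimensional fibers there, so it is the structure sheaf of a finite scheme isomorphic to $\PP\cQ$. We conclude that $\cQ=\bigoplus\OO_{p_i}$, which means that $\cV^{(j)}$ is generated by its sections.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{thm-GG}]
($\Leftarrow$) Assume (1) and (2). The zero divisor is admissible by Lemma \ref{lem-admissible}, so
$$h^0(X,\cW(L))\geq\chi(\bw(L))=\chi(\bv)+m>(n+1)k.$$
By (\ref{eq-k1}), we get $h^0(L-A)\geq k$. Hence Proposition \ref{prop-main} applies. Let $N$ and $Z$ be as in that proposition, and let $\cV$ be a general bundle in $M(\bw(L)^{(k)})$.

Every nonzero subdivisor of $Z$ is a negative cycle. By Proposition \ref{prop-localgg}, $\cV|_Z$ is globally generated with no $H^1$. The subscheme $T$ defined by $\cJ(N)$ is contained in $Z$, so the quotient $\cV|_T$ has the same two properties. In the sequence
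$$0\to\cV\te\cJ(N)\to\cV\to\cV|_T\to0,$$
the first term is globally generated with no higher cohomology by Proposition \ref{prop-main}(2). Therefore $\cV$ is globally generated and has no higher cohomology.

Proposition \ref{prop-main}(2) also shows that $\cV(-H)$ is generated by global sections away from $Z$. Since $H$ is very ample, the sections of $\cV$ embed the part of $\PP\cV$ lying over $X\setminus Z$. We have
$$h^0(X,\cV)-(m-k)=\chi(\bv)\geq r+2.$$
By Lemmas \ref{lem-trisecant} and \ref{lem-modification}(2), the slope stable sheaf $\cV^{(m-k)}$ is globally generated and has no higher cohomology. Its character is $\bv$.

($\Rightarrow$) Suppose the general $\cV\in M(\bv)$ is globally generated, and write $\nu=\nu(\bv)$. Then $\nu$ is nef. The bundle $\cV$ is not trivial, since $\Delta(\bv)>0$. Hence $\mu(\bv)>0$ and $h^0(X,\cV)\geq r+1$. By Theorem \ref{thm-BN}, $h^0(X,\cV)=\chi(\bv(-D))$ for some admissible $D$. By (\ref{eq-lower}), all sections vanish on $D$. Thus $D=0$ and $h^0(X,\cV)=\chi(\bv)$.

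If $\chi(\bv)=r+1$, there is an exact sequence
$$0\to(\det\cV)^{-1}\to\OO_X^{r+1}\to\cV\to0.$$
It gives $\Delta(\bv)=\frac12(r+1)\nu^2$, and so
$$\frac{\chi(\bv)}r=\chi(\OO_X)-\frac12\nu\cdot K-\frac r{r+1}\Delta(\bv).$$
Since $\nu$ is nef, $-\nu\cdot K$ is at most a fixed multiple of $\mu(\bv)$. For $C$ large, (\ref{eq-range}) makes the right-hand side negative, which is absurd. This proves (1).

For (2), let $D$ be a negative cycle with $\chi(\bv|_D)\leq r$. It is admissible by Lemma \ref{lem-admissible}. By (\ref{eq-k2}) and (\ref{eq-m}),
$$h^0(X,\ad\cW(K+D))\leq n\,h^0(A+D)\leq m.$$
Lemma \ref{lem-modification}(3) shows that the general $\cV\in M(\bv)$ is $D$-good. It has no fixed curves, so $H^1(D,\cV|_D)=0$ by Lemma \ref{lem-cup} and Proposition \ref{prop-fixed}. Thus $\cV|_D$ is a globally generated bundle of rank $r$ with $h^0(D,\cV|_D)=\chi(\bv|_D)\leq r$. It must be trivial. Hence $\chi(\bv|_D)=r$ and $\nu\cdot D=0$, as required.
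\end{proof}

\begin{example}
On a Hirzebruch or del Pezzo surface, the computation in Example \ref{ex-BN} shows that condition (2) of Theorem \ref{thm-GG} just says that $\nu(\bv)$ is nonnegative on the negative curves. This agrees with the classification in \cite{CHHirzebruch}.

On other surfaces, nefness is not enough. An irreducible negative curve of arithmetic genus $g\geq1$ must have $\nu(\bv)$-degree greater than $g$. On a connected negative definite configuration of curves orthogonal to $\nu(\bv)$, condition (\ref{eq-star}) reads $\chi(\OO_D)\geq1$ for all cycles $D>0$. This is Artin's criterion \cite{Artin} for the configuration to contract to a smooth point or a rational singularity.
\end{example}

\subsection{Notes on the hypotheses}\label{ssec-notes} The assumption $r\geq2$ cannot be dropped. Let $X$ be the minimal resolution of the cone over a smooth plane cubic, and let $L$ be the pullback of $\OO(a)$ for $a\gg0$. Then $L$ is base point free and $h^0(L)=\chi(L)+1$. Let $\cV$ be the twist of $L$ by the ideal of $\chi(L)$ general points. Its discriminant grows quadratically in $a$, but $h^0(X,\cV)=1$ while $\beta=0$.

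For line bundles on a very general blowup of $\PP^2$, the assertion that fixed curves explain all speciality is a form of the Segre-Harbourne-Gimigliano-Hirschowitz conjecture. Theorem \ref{thm-BN} proves an analogue in higher rank and large discriminant, with no generality assumption on the surface. It says nothing about the conjecture itself.

By Theorem \ref{thm-constant}(1), the term $|\mu(\bv)|$ in (\ref{eq-range}) can matter for $h^0$ only for slopes approaching the boundary of the pseudoeffective cone. Theorem \ref{thm-constant}(2) handles this boundary when it is governed by finitely many contractions. We do not know what happens near a round part of the boundary, or in the presence of infinitely many negative curves.

\begin{problem}
Let $X$ be an arbitrary smooth projective surface. Does the general bundle in $M(\bv)$ have $h^0=\beta(\bv)$ as soon as $\Delta(\bv)$ exceeds a constant depending only on $X$, $H$ and $r$?
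\end{problem}

\end{document}
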